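\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\ve}{\varepsilon}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}

\title{Minimal subshifts with prescribed nonexpansive hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every nonempty closed set of hyperplanes in $\R^d$ is the nonexpansive set of a minimal, uniquely ergodic $\Z^d$-subshift. This solves the realization problem of Boyle and Lind in every dimension, and for $d=2$ it answers a question of Hochman.
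\end{abstract}

\maketitle

\section{Introduction}

The study of a $\Z^d$-action along subspaces of $\R^d$ goes back to Milnor's work on directional entropy \cite{milnor}, and was made systematic by Boyle and Lind \cite{BL}. They found that invariants such as entropy vary regularly as long as the subspace remains {\it expansive}, and may change abruptly otherwise. The nonexpansive hyperplanes thus play the role which Weyl chamber walls play for Anosov actions.

\begin{definition}
Let $\alpha$ be a continuous action of a lattice $\Lambda \subset \R^d$ on a compact metric space $X$. A linear subspace $H \subset \R^d$ is {\it expansive} if there are $R,\delta>0$ such that any two distinct points $x,y$ satisfy $\dist(\alpha(a)x,\alpha(a)y)>\delta$ for some $a \in \Lambda$ within distance $R$ of $H$. We write $\mc N(X)$ for the set of hyperplanes which are not expansive.
\end{definition}

For a $\Z^d$-action on an infinite space, Boyle and Lind proved that $\mc N(X)$ is a nonempty closed subset of the Grassmannian, and that a proper subspace is nonexpansive exactly when it lies in a member of $\mc N(X)$. So this one set records all expansive behavior of the action, and one would like to know what it can be (see \cite{BL} and \cite[Section 11]{boyle}).

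\begin{problem}[Boyle-Lind]
\label{prob:BL}
Which nonempty closed sets of hyperplanes in $\R^d$ are equal to $\mc N(X)$ for some $\Z^d$-action?
\end{problem}

For $d=2$, Boyle and Lind realized every closed set with at least two elements. Hochman \cite{hochman} completed the planar case by realizing a single irrational line. General closed sets are obtained in both papers by taking unions of systems with few nonexpansive lines. This led Hochman to ask for indecomposable examples \cite[Problem 1.2]{hochman}.

\begin{problem}[Hochman]
\label{prob:H}
Is every nonempty closed set of lines in $\R^2$ the nonexpansive set of a transitive $\Z^2$-action? Of a minimal one? Of one with an ergodic measure of full support?
\end{problem}

Since then, Guillon and Zinoviadis have shown that the sets arising from $\Z^2$ shifts of finite type are the effectively closed ones \cite{zinoviadis}. For general $d$, the set $\mc N(X)$ was computed for algebraic actions in \cite{ELMW}, and restrictions on nonexpansive half-spaces were found in \cite{DMP,BDP}. To our knowledge Problem \ref{prob:H} has remained open, as has Problem \ref{prob:BL} for $d \ge 3$, even for a single hyperplane containing no nonzero integer vector. We settle both problems.

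\begin{theorem}
\label{thm:main}
Let $d \ge 2$ and let $\mc K$ be a nonempty closed set of hyperplanes in $\R^d$. Then there is a minimal, uniquely ergodic subshift $M$ over a finite alphabet, on which $\Z^d$ acts freely, such that $\mc N(M)=\mc K$.
\end{theorem}

The closest earlier construction is Hochman's. He uses a reversible cellular automaton which can simulate any other, and lets it simulate itself infinitely often, in the manner of G\'acs \cite{gacs}, with a small shift at each level. The shifts add up to the desired slope. In dimension $d$ this plan calls for $d-1$ automata, and they must commute at every intermediate stage of their computations.

We obtain commutativity by a time change resembling the one in Vinhage's counterexample to the Katok-Spatzier conjecture \cite{vinhage}: start from a product of rank one systems, and change the time in one factor by a cocycle which is read from the others. The cocycle equation guarantees that the result is again an abelian action. Here some factors only keep time, and the others are one-parameter machines which the timekeepers drive forward and backward. Passing data between finitely many such machines gives a simulator for arbitrary commuting tuples (Proposition \ref{prop:universal}). We then replace Hochman's chain of simulations by a tree whose branches converge to the points of $\mc K$. Distinct primes attached to the vertices prevent a minimal subset from losing any branch.

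The only result from the literature used in the proof is that $\mc N(X)$ is closed. Section \ref{sec:remarks} discusses some features of the examples and the questions they leave open.

\section{Local rules, cocycles and time changes}

Throughout, $d=k+1$, and points of $\Z^d$ are written $(n,t)$ with $n \in \Z$ and $t \in \Z^k$. We call $n$ the horizontal coordinate. The shift action on configurations $x : \Z^d \to \mc A$ is $(\alpha(a)x)(b)=x(a+b)$, and $\sigma=\alpha(1,0)$. A {\it subshift} is a nonempty closed invariant set of configurations over a finite alphabet $\mc A$. The sequence $x(\cdot,t)$ is {\it row} $t$ of $x$. When $\mc A$ is a product, its coordinates are called {\it tracks}, and a group of tracks is called a {\it layer}. Let $e_1,\dots,e_k$ be the standard basis of $\Z^k$.

\begin{definition}
A subshift $X$ {\it has radius} $\rho$ if for each $e \in \{\pm e_1,\dots,\pm e_k\}$ there is a function $f_e$, called a {\it local rule}, such that for all $x \in X$ and all $(n,t)$,
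\[ x(n,t+e)=f_e\big(x(n-\rho,t),\dots,x(n+\rho,t)\big). \]
\end{definition}

Such a subshift is the set of space-time diagrams of $k$ commuting automorphisms of a $\Z$-subshift, so we think of the case $k=1$ as rank one. If a family of configurations obeys common local rules, so does the subshift it generates.

\begin{definition}
Let $Z$ be a $\Z^d$-subshift of radius $\rho$. A {\it clock} on $Z$ is a map $\beta : \Z^k \times Z \to \Z$ which satisfies
\begin{equation}
\label{eq:cocycle}
\beta(t+t',z)=\beta(t',z)+\beta(t,\alpha(0,t')z), \qquad \beta(t,\sigma z)=\beta(t,z),
\end{equation}
and for which $\beta(\pm e_i,z)$ lies in $\{-1,0,1\}$ and depends only on $z(-\rho,0),\dots,z(\rho,0)$.
\end{definition}

\begin{lemma}
\label{lem:time-change}
Let $Z$ be a $\Z^d$-subshift and $Y$ a $\Z^2$-subshift, both of radius $\rho$, and let $\beta$ be a clock on $Z$. Then the configurations
\[ (n,t) \mapsto \big(z(n,t),\,y(n,\beta(t,z))\big), \qquad z \in Z,\ y \in Y, \]
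form a $\Z^d$-subshift $Z \times_\beta Y$ of radius $\rho$.
\end{lemma}

\begin{proof}
The set is a continuous image of $Z \times Y$, hence closed. By \eqref{eq:cocycle}, shifting the configuration of $(z,y)$ by $(n',t')$ gives the configuration of $(\alpha(n',t')z,\alpha(n',\beta(t',z))y)$, so the set is invariant. To compute the symbol at $(n,t+e)$, update the first layer by the rule of $Z$, and read the increment $\beta(t+e,z)-\beta(t,z)=\beta(e,\alpha(n,t)z)$ from row $t$. According as it is $1$, $-1$ or $0$, apply to the second layer the forward rule of $Y$, the backward rule, or the identity.
\end{proof}

The formula comes from the reparameterization $(t,s) \mapsto (t,s+\beta(t,z))$ of the product of the vertical actions on $Z$ and $Y$. It is a discrete form of the triangular time change in \cite[Section 6]{vinhage}.

We will need clocks of arbitrarily long period whose alphabet and local rules do not depend on the period. This is a periodic, reversible form of the firing squad problem. Its solution by repeated halving is classical \cite{minsky}, and reversible solutions were given in \cite{imai-morita}. We prove the exact version we need.

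\begin{lemma}
\label{lem:squad}
For each $P \ge 1$ there is a $\Z^2$-subshift $Q_P$ of radius $3$ with the following properties. One of its tracks, the {\rm counter}, has values in $\Z/P\Z$ and is constant along rows. For every power of two $\ell \ge 8$, there is a point $q_\ell \in Q_P$, fixed by the shifts $(\ell,0)$ and $(0,P\ell)$, whose counter in row $s$ is $\floor{s/\ell} \bmod P$.
\end{lemma}

\begin{proof}
For $s \in \Z$ put $\mu(s)=2^{j+1}$, where $j \ge 0$ is least such that $\dist(s+\frac12,\ell\Z)<2^j$. Then $\mu(s)$ divides $\ell$. Let $E=\{-3,-1,1,3\}$, thought of as a set of particle speeds, and define
\[ \In(n,s)=\{\ve \in E : \mu(s-1) \mid n-\ve s\}, \qquad \Out(n,s)=\{\ve \in E : \mu(s) \mid n-\ve s\}. \]
Then
\begin{equation}
\label{eq:transport}
\ve \in \Out(n,s) \iff \ve \in \In(n+\ve,s+1).
\end{equation}
Put $g(n)=0$ if $\ell/2$ divides $n$. Otherwise let $g(n) \in \{\pm1\}$ be the odd part of $n$ modulo $4$. Let $E_1=\{1,-3\}$ and $E_{-1}=\{-1,3\}$. Call $(n,s)$ {\it active} if $g(n) \ne 0$ and $\ell \nmid s$.

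We claim that at every site exactly one of the following holds, where $g=g(n)$:
\begin{enumerate}
\item[(i)] the site is active, and $(\In,\Out)$ is $(E_{-g},E)$ or $(E,E_g)$;
\item[(ii)] $\In=\Out$, and if the site is active, this set contains neither $E_1$ nor $E_{-1}$.
\end{enumerate}
Suppose that $s \equiv 2^j \pmod \ell$ with $1 \le 2^j \le \ell/4$. Then $\mu(s-1)=2^{j+1}$ and $\mu(s)=2^{j+2}$. If $n$ is an odd multiple of $2^j$, the site is active and $(\In,\Out)=(E,E_g)$. Otherwise both sets are empty. For $s \equiv -2^j$ the two moduli are exchanged, and we get $(E_{-g},E)$ or two empty sets.

For all other $s$ we have $\mu(s-1)=\mu(s)$, so $\In=\Out$. If $s \equiv 0$, no site is active. If $s \equiv \ell/2$, then $\mu(s)=\ell$, and $\In \neq \emptyset$ forces $g(n)=0$. In the remaining case $2^{j-1}<\dist(s,\ell\Z)<2^j$ for some $j \ge 2$, and $\mu(s)=2^{j+1}$. Two speeds in $\In$ differing by $4$ would give $2^{j+1} \mid 4s$, contradicting these inequalities. This proves the claim. In particular, $\In$ and $\Out$ determine each other, by a rule independent of $\ell$, once we know $g(n)$ and whether $\ell \mid s$.

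Let $q_\ell(n,s)$ record $\In(n,s)$, $\Out(n,s)$, $g(n)$, the parity of $s$, whether $\ell \mid s$, and $\floor{s/\ell} \bmod P$. It has the required periods. Now $\ell \mid s+1$ exactly when $s$ is odd and $\mu(s)=2$. Given any four consecutive sites of row $s$, we have $\mu(s)=2$ exactly when $1 \in \Out$ at two of them. Together with \eqref{eq:transport} and the claim, this computes row $s+1$ from row $s$ by a rule of radius $3$. Likewise, $\ell \mid s-1$ exactly when $s$ is odd and $\mu(s-1)=2$, which can be read from $\In(\cdot,s)$. This gives the backward rule. Neither rule depends on $\ell$, so we may let $Q_P$ be the subshift generated by all the $q_\ell$.
\end{proof}

\section{Nonexpansive hyperplanes and holes}

We collect the facts needed to follow $\mc N$ through the construction.

\begin{lemma}
\label{lem:basic}
The following hold for lattice actions on nonempty compact metric spaces.
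\begin{enumerate}
\item $\mc N$ is unchanged by conjugacy and by restriction to a finite index subgroup. Replacing $\alpha$ by $\alpha \circ D$, for an invertible linear map $D$, replaces $\mc N$ by $D^{-1}\mc N$.
\item If $X' \subset X$ is closed and invariant, then $\mc N(X') \subset \mc N(X)$.
\item For a finite product or a finite disjoint union, $\mc N$ is the union of the sets $\mc N$ of the pieces.
\item If two distinct points of a subshift agree on a half-space, then the hyperplane parallel to its boundary is nonexpansive.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use uniform continuity of the conjugacy, or of the maps $\alpha(a)$ for finitely many coset representatives $a$, and note that $D$ distorts distances by a bounded factor. Parts (2) and (3) are immediate from the definition. For (4), shift the pair so that the origin lies arbitrarily deep in the half-space.
\end{proof}

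For $\theta \in \R^k$ let $H_\theta=\{(n,t) \in \R^d : n=\theta \cdot t\}$, and put $\Theta(X)=\{\theta : H_\theta \in \mc N(X)\}$.

\begin{lemma}
\label{lem:slopes}
If $X$ has radius $\rho$, every member of $\mc N(X)$ is of the form $H_\theta$ with $\|\theta\|_\infty \le \rho$.
\end{lemma}

\begin{proof}
Any other hyperplane is the kernel of a form $\lambda(n,t)=\lambda_0n+\sum \lambda_it_i$ such that $c=|\lambda_i|-\rho|\lambda_0|>0$ for some $i \ge 1$. Put $C=|\lambda_i|+\rho|\lambda_0|$. One of the rules $f_{\pm e_i}$ computes the symbol at any site from sites where $\lambda$ is smaller by an amount in $[c,C]$. The other computes it from sites where $\lambda$ is larger by such an amount. So if $R \ge C$, two points which agree on $\{|\lambda| \le R\}$ also agree on $\{|\lambda| \le R+c\}$, and by induction they are equal.
\end{proof}

For $\xi \in \Z^k$ define the shear $S_\xi(n,t)=(n-\xi \cdot t,t)$, and put $X^\xi=\{x \circ S_\xi : x \in X\}$. The shift action on $X^\xi$ is conjugate to the linear time change $\alpha \circ S_\xi$ of $X$. If $X$ has radius $\rho$, then $X^\xi$ has radius $\rho+\|\xi\|_\infty$, and
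\begin{equation}
\label{eq:shear}
\Theta(X^\xi)=\Theta(X)+\xi.
\end{equation}

Finally, we measure distance from periodicity as is usual for Toeplitz sequences \cite{jacobs-keane}.

\begin{definition}
A site $a \in \Z^d$ is an {\it $N$-hole} of a configuration $x$ if $x$ is not constant on $a+N\Z^d$. The set of $N$-holes is periodic, and we denote its density by $\eta_N(x)$.
\end{definition}

The number $\eta_N(x)$ is unchanged by shifts, shears and permutations of the coordinates. It is subadditive over tracks, and does not increase when $N$ is replaced by a multiple. In any coset of a finite index subgroup $\Gamma \subset \Z^d$, the $N$-holes have relative density at most $[\Z^d:\Gamma]\,\eta_N(x)$.

\section{Rank one machines and a universal subshift}

We first build a rank one system which evaluates an arbitrary local rule. Let $\mc B$ be a finite alphabet and $w=|\mc B|^3$. Write triples in $\mc B^3$ as $b=(b_{-1},b_0,b_1)$, and fix a bijection $\kappa : \mc B^3 \to \{4,4^2,\dots,4^w\}$. Let $\ell \ge 4^{w+1}$ be a power of two, and put $\Sigma=\kappa(\mc B^3)+4\ell\Z$. The group of translations preserving $\Sigma$ is exactly $4\ell\Z$.

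The {\it code} of $z \in \mc B^\Z$ is the triple of binary sequences $c(z)=(c_{-1},c_0,c_1)$ which vanish outside $\Sigma$ and satisfy
\[ c_j(4\ell i+\kappa(b))=1 \iff b_j=z_i. \]
It determines $z$. For $f : \mc B^3 \to \mc B$, write $f(z)$ for the sequence $i \mapsto f(z_{i-1},z_i,z_{i+1})$.

\begin{lemma}
\label{lem:machine}
There is a $\Z^2$-subshift $\mc V$ of radius $5$, depending only on $k$, with three {\rm input} tracks, three {\rm output} tracks and a {\rm mask} track among its tracks, such that the following holds. For all $\mc B$, $\ell$, $f$ and $z$ as above there is a point $V_{f,z} \in \mc V$ such that:
\begin{enumerate}
\item in rows $-4k\ell \le s \le 0$ the input is $c(z)$, and the other tracks do not depend on $z$;
\item in row $2\ell$ the output is $c(f(z))$;
\item $V_{f,\sigma z}=\sigma^{4\ell}V_{f,z}$, and in every row the mask is the indicator function of $\Sigma$;
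\item for $-4k\ell \le s \le 2\ell$, the symbol $V_{f,z}(n,s)$ depends only on those $z_i$ for which $|i-\floor{n/4\ell}| \le 2$, and for each such $s$ it is independent of $z$ for $n$ outside at most $4w$ residue classes modulo $4\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
One layer of $V_{f,z}$ is $q_\ell \in Q_{4k+2}$. The other tracks are binary: the mask, and input, output and table tracks $I_j$, $O_j$, $G_j$ for $j \in \{-1,0,1\}$. In row $0$ the mask is the indicator of $\Sigma$, the input is $c(z)$, the output is zero, and $G_j$ is the indicator of
\[ \{\ell+2\kappa(b')-\kappa(b) : b,b' \in \mc B^3,\ b'_j=f(b)\}+4\ell\Z. \]
The binary tracks of row $s+1$ are obtained from row $s$ according to the counter of row $s$.
\begin{itemize}
\item If the counter is $0$, move $I_j$ to the left by $4j+1$ sites.
\item If the counter is $1$, add $I_{-1}I_0I_1G_j$ to $O_j$ modulo $2$ at each site where the mask is $1$. Then move each $I_j$ two sites to the right and each $G_j$ two sites to the left.
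\item Otherwise, do nothing.
\end{itemize}
Each step is invertible, so this defines all rows. The forward and backward rules have radius $5$ and do not depend on $\mc B$, $\ell$, $f$ or $z$. Let $\mc V$ be generated by all the points $V_{f,z}$.

Property (1) holds since the counter is neither $0$ nor $1$ for $-4k\ell \le s<0$, and (3) is clear. For (2), put $b^i=(z_{i-1},z_i,z_{i+1})$. In row $\ell$ we have $I_j(n)=c_j(n+\ell+4\ell j)$. Hence in row $\ell+r$, for $0 \le r<\ell$, the product $I_{-1}I_0I_1$ equals $1$ exactly at the sites
\[ n=4\ell i+\kappa(b^i)-\ell+2r, \qquad i \in \Z. \]
Such a site can lie in $\Sigma$ only if $n=4\ell i+\kappa(b')$ for some $b'$, and for given $i$ and $b'$ this happens for exactly one $r$. At that moment the value of $G_j$ at $n$ is its initial value at
\[ n+2r=4\ell i+\ell+2\kappa(b')-\kappa(b^i). \]
The residue of $2\kappa(b')-\kappa(b)$ modulo $4\ell$ determines $b$ and $b'$. Indeed, since $\ell \ge 4^{w+1}$, a coincidence gives an equality $2\kappa(b')+\kappa(\tilde b)=2\kappa(\tilde b')+\kappa(b)$, in which each side is an odd power of two plus an even power of two. So the value added to $O_j(4\ell i+\kappa(b'))$ is $1$ exactly when $b'_j=f(b^i)$. This proves (2).

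In the rows considered in (4), only the input and output depend on $z$. Each $I_j$ is a translate of $c_j$ by at most $5\ell$, the amount being independent of $z$. The output is supported in $\Sigma$, and its value at $4\ell i+\kappa(b')$ depends only on $b^i$. This proves (4).
\end{proof}

We now run finitely many copies of $\mc V$ on different clocks. Each copy computes, holds its result long enough for it to be copied, and is then run backward, as in Bennett's scheme for reversible computation \cite{bennett}. From now on put
\[ B=20k, \qquad \Lambda_\ell=16k\ell\Z \times 16\ell\Z^k, \qquad A_\ell(n,t)=\frac{1}{8\ell}(Bn,t). \]
Thus $A_\ell\Lambda_\ell=2kB\Z \times 2\Z^k$ and $A_\ell H_\theta=H_{B\theta}$.

\begin{proposition}
\label{prop:universal}
There is a $\Z^d$-subshift $\mc U$ of radius $B$ with the following property. For every $\Z^d$-subshift $Y$ of radius $2B$, over any alphabet, and every $\ve>0$, there are a power of two $\ell$ and a continuous injection $\Phi : Y \to \mc U$ such that:
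\begin{enumerate}
\item $\alpha(a)\Phi(y)=\Phi(\alpha(A_\ell a)y)$ for all $a \in \Lambda_\ell$ and $y \in Y$;
\item the sets $\alpha(a)\Phi(Y)$, for $a \in \Z^d/\Lambda_\ell$, are pairwise disjoint;
\item $\eta_{16k\ell N}(\Phi(y)) \le \ve\,\eta_N(y)$ for all $y \in Y$ and $N \ge 1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cut each row of $y \in Y$ into blocks of length $m=2kB$, starting at the multiples of $m$. Let $\mc B$ be the alphabet of blocks, and let $y_u \in \mc B^\Z$ be the blocked version of row $u \in \Z^k$. Composing at most $k$ local rules of $Y$, we obtain for each $e \in \{-1,0,1\}^k$ a map $F_e : \mc B^3 \to \mc B$ with $y_{u+e}=F_e(y_u)$ for all $y$ and $u$. Let $\ell$ be a large power of two.

\smallskip
{\it The clocks.} Let $Z$ be the subshift of configurations $(n,t) \mapsto (z_1(n,t_1),\dots,z_k(n,t_k))$ with $z_i \in Q_{16}$. It has radius $3$, hence also radius $5$. Let $\psi : \Z/16\Z \to \Z$ equal $-1$ on $\{4,\dots,7\}$, $1$ on $\{8,\dots,11\}$ and $0$ elsewhere. For $u \in \Z^k$ set
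\[ \beta_u(e_i,z)=\psi\big((\mbox{counter of $z_i$ in row $0$})-8u_i\big). \]
This depends only on $z_i$, which is not moved by $e_j$ for $j \ne i$. So adding the $k$ Birkhoff sums defines a clock $\beta_u$ on $Z$, which depends only on the class of $u$ modulo $2\Z^k$. At the point $z^\ell \in Z$ given by $z_1=\dots=z_k=q_\ell$, we have $\beta_u(t,z^\ell)=\tau_u(t)-\tau_u(0)$, where
\[ \tau_u(t)=2\ell-\sum_{i=1}^k \max\big\{0,\ \dist(t_i-8\ell u_i,16\ell\Z)-4\ell\big\} \ \in\ [-4k\ell,2\ell]. \]
Consider the cubes
\[ \Omega_u=8\ell u+[-8\ell,8\ell)^k, \qquad \Omega_u^\circ=8\ell u+[-4\ell,4\ell)^k. \]
The cubes $\Omega_u$, with $u$ in a fixed class modulo $2$, partition $\Z^k$. The cubes $\Omega^\circ_u$, with $u$ arbitrary, also partition $\Z^k$, and $\tau_u=2\ell$ on $\Omega_u^\circ$.

\smallskip
{\it The simulating configuration.} Define $\Phi_0(y)$ as follows. Its first layer is $z^\ell$. It has one more layer for each pair $(\bar u,e) \in (\Z/2\Z)^k \times \{-1,0,1\}^k$, given by
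\begin{equation}
\label{eq:layer}
(n,t) \mapsto V_{F_e,\,y_u}(n,\tau_u(t)), \qquad \mbox{where } u \equiv \bar u \mbox{ and } t \in \Omega_u.
\end{equation}
By Lemma \ref{lem:machine}(2),
\begin{equation}
\label{eq:display}
\mbox{if } t \in \Omega_u^\circ, \mbox{ the output of layer } (u \bmod 2,e) \mbox{ in row } t \mbox{ is } c(y_{u+e}).
\end{equation}
Taking $e=0$ shows that the continuous map $\Phi_0$ is injective.

\smallskip
{\it The local rules.} We claim that $\Phi_0(y)$ obeys local rules of radius $5$ which do not depend on $Y$, $\ell$ or $y$. Let $t'=t \pm e_i$. The first layer is updated by the rule of $Z$. In particular, the residues of all $\floor{t_j/\ell}$ and $\floor{t_j'/\ell}$ modulo $16$ can be read locally from row $t$.

Fix a layer with first index $\bar u$, and let $u,u' \equiv \bar u$ satisfy $t \in \Omega_u$ and $t' \in \Omega_{u'}$. The residues tell us whether $u=u'$. If so, this layer and the first one coincide in rows $t$ and $t'$ with a point of $Z \times_{\beta_u} \mc V$, and we apply the rule of Lemma \ref{lem:time-change}.

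If $u \ne u'$, then $\dist(t_i'-8\ell u_i,16\ell\Z) \ge 8\ell-1$, so $\tau_u(t')=\tau_{u'}(t')<0$. By Lemma \ref{lem:machine}(1), the rule of Lemma \ref{lem:time-change} still gives the correct value of every track except the input, which must now be $c(y_{u'})$. Let $u^*$ be such that $t \in \Omega^\circ_{u^*}$. Then $8\ell\|u'-u^*\|_\infty \le 12\ell+1$, so $e^*=u'-u^*$ lies in $\{-1,0,1\}^k$. Both $e^*$ and $u^* \bmod 2$ are determined by $\bar u$ and the residues above, in a way independent of $\ell$. By \eqref{eq:display}, we get the required input by copying, site by site, the output of layer $(u^* \bmod 2,e^*)$ in row $t$. This proves the claim.

Now stretch horizontally: put $\Phi(y)(4kn,t)=\Phi_0(y)(n,t)$, and fill all other columns with a new blank symbol. These configurations obey fixed rules of radius $20k=B$ over a fixed alphabet. Let $\mc U$ be the subshift they generate as $Y$, $\ell$ and $y$ vary.

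\smallskip
{\it The three properties.} By \eqref{eq:layer} and Lemma \ref{lem:machine}(3), shifting $\Phi_0(y)$ by $(4\ell,0)$ or $(0,16\ell e_i)$ amounts to shifting $y$ by $(m,0)$ or $(0,2e_i)$, respectively. This gives (1). If $\alpha(n,t)\Phi(y)=\Phi(y')$, then comparing masks gives $16k\ell \mid n$, and comparing the counters of the first layer gives $16\ell \mid t_i$ for all $i$. This gives (2).

For (3), Lemma \ref{lem:machine}(4) shows that $\Phi(y)(a)$ depends only on the restriction of $y$ to a set $W(a)$ of at most $5 \cdot 2^km$ sites. By (1) we may assume that $W(a+b)=W(a)+A_\ell b$ for $b \in \Lambda_\ell$. Moreover we may take $W(a)=\emptyset$ except on a proportion at most $6^kw/\ell$ of the cosets of $\Lambda_\ell$. If $W(a)$ contains no $N$-hole of $y$, then by (1) $\Phi(y)$ is constant on $a+N\Lambda_\ell$, which contains $a+16k\ell N\Z^d$. Since $A_\ell\Lambda_\ell$ has index $2^km$, averaging over each coset of $\Lambda_\ell$ gives
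\[ \eta_{16k\ell N}(\Phi(y)) \le \frac{6^kw}{\ell} \cdot 5 \cdot 2^km \cdot 2^km \cdot \eta_N(y). \]
As $w$ and $m$ do not depend on $\ell$, (3) holds once $\ell$ is large.
\end{proof}

\section{Construction of the subshift}

Fix a nonempty closed set $\mc K$ of hyperplanes. We organize it into a forest, each vertex $v$ of which carries a nonempty compact set $K_v \subset [-1,1]^k$.

For each of the $d$ coordinates, consider the members of $\mc K$ whose normal vector has an entry of largest absolute value in that coordinate. If there are any, create a root $v$, and let $D_v$ be the permutation matrix exchanging that coordinate with the horizontal one. These members of $\mc K$ are then the hyperplanes $D_v^{-1}H_\theta$, with $\theta$ in a compact set $K_v \subset [-1,1]^k$. The children of a vertex $v$ are the symbols $v\xi$, where $\xi \in \Z^k \cap [-B,B]^k$ and
\[ K_{v\xi}:=(BK_v-\xi) \cap [-1,1]^k \ne \emptyset. \]
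Every vertex has at least one and at most $(2B+1)^k$ children, and
\begin{equation}
\label{eq:K}
K_v=\bigcup_\xi \tfrac1B(K_{v\xi}+\xi).
\end{equation}
We write $|v|$ for the depth of $v$, roots having depth $0$, and $v' \succeq v$ if $v'$ is $v$ or a descendant of $v$.

Choose distinct primes $p_v$, one for each vertex, none dividing $10k$. Let $C_v$ be the finite subshift generated by $(n,t) \mapsto n \bmod p_v$. The subshift $C_v \times \prod_\xi \mc U^\xi$, with the product taken over the children of $v$, has radius $2B$. Apply Proposition \ref{prop:universal} to it with $\ve=\frac12(2B+1)^{-k}$, and call the results $\ell_v$ and $\Phi_v$. Define
\[ X_{v,0}=\mc U, \qquad X_{v,r+1}=\bigcup_{a \in \Z^d/\Lambda_{\ell_v}} \alpha(a)\,\Phi_v\Big(C_v \times \prod_\xi X_{v\xi,r}^{\,\xi}\Big). \]
By induction these are subshifts which decrease with $r$, so $X_v=\bigcap_r X_{v,r}$ is a subshift of radius $B$. Since $\Phi_v$ is injective and its translates have disjoint images,
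\begin{equation}
\label{eq:X}
X_v=\bigsqcup_{a \in \Z^d/\Lambda_{\ell_v}} \alpha(a)\,\Phi_v\Big(C_v \times \prod_\xi X_{v\xi}^{\,\xi}\Big).
\end{equation}

\begin{lemma}
\label{lem:Xv}
For every vertex $v$:
\begin{enumerate}
\item $\mc N(X_v) \subset \{H_\theta : \theta \in K_v\}$;
\item for every $r \ge 0$ there is an $N$ such that $\eta_N \le 2^{-r}$ on $X_v$, and every prime factor of $N$ divides $2k$ or is $p_{v'}$ for some $v' \succeq v$;
\item for every $v' \succeq v$ there is a continuous $\chi : X_v \to \Z/p_{v'}\Z$ with $\chi \circ \sigma=\chi+1$;
\item $\Z^d$ acts freely on $X_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:X}, \eqref{eq:shear} and Lemma \ref{lem:basic},
\[ \Theta(X_v)=\bigcup_\xi \tfrac1B(\Theta(X_{v\xi})+\xi). \]
By Lemma \ref{lem:slopes}, for every $v$ each point of $\Theta(X_v)$ is within $B+1$ of $K_v$ in the supremum norm. Comparing with \eqref{eq:K}, we can improve this bound by induction to $(B+1)B^{-r}$ for every $r$. So $\Theta(X_v) \subset K_v$, and Lemma \ref{lem:slopes} shows that there are no other nonexpansive hyperplanes.

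(2) We induct on $r$ for all vertices at once, the case $r=0$ being trivial. Let $N$ be the product of $p_v$ and the integers provided for the children of $v$. Then $\eta_N \le (2B+1)^k2^{-r}$ on $C_v \times \prod_\xi X_{v\xi}^{\,\xi}$. By Proposition \ref{prop:universal}(3), $\eta_{16k\ell_vN} \le 2^{-r-1}$ on $X_v$.

(3) We induct on $|v'|-|v|$. The product $C_v \times \prod_\xi X_{v\xi}^{\,\xi}$ has a function $\chi_0$ of the required kind. It comes from $C_v$ if $v'=v$, and from a child otherwise, since shears do not change $\sigma$. For $0 \le n<16k\ell_v$ and $t \in [0,16\ell_v)^k$, put
\[ \chi\big(\alpha(n,t)\Phi_v(y)\big)=n+16k\ell_v\,(2kB)^{-1}\chi_0(y), \]
with the inverse taken modulo $p_{v'}$. Since $\sigma^{16k\ell_v}\Phi_v=\Phi_v\sigma^{2kB}$, we have $\chi \circ \sigma=\chi+1$.

(4) Suppose that $(n,t)$ fixes a point of $X_v$. By \eqref{eq:X} it lies in $\Lambda_{\ell_v}$, and for any child $v\xi$ the integer vector $S_\xi A_{\ell_v}(n,t)$ fixes a point of $X_{v\xi}$. The vertical part of this vector is $t/(8\ell_v)$. The argument can be repeated indefinitely, so $t=0$. By (3), $n$ is then divisible by infinitely many primes, so $n=0$.
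\end{proof}

Let $X$ be the product of the $X_v$ over the roots $v$, where $a \in \Z^d$ acts on the factor $X_v$ by $\alpha(D_va)$. After permuting the coordinates in each factor, $X$ is a subshift. Extend the matrices $D_v$ to all vertices by $D_{v\xi}=S_\xi A_{\ell_v}D_v$, and put
\[ \mc K_v=\{D_v^{-1}H_\theta : \theta \in K_v\}. \]
Since $S_\xi A_{\ell_v}H_\theta=H_{B\theta-\xi}$, equation \eqref{eq:K} shows that $\mc K=\bigcup_{|v|=r}\mc K_v$ for every $r$. In the slope coordinate of its root, $\mc K_v$ has diameter at most $2B^{-|v|}$.

\begin{lemma}
\label{lem:unfold}
For every $r \ge 0$ there is an integer $N_r \ge 1$ with the following properties. Each prime factor of $N_r$ divides $2k$ or is $p_v$ for some $v$ with $|v|<r$. The lattice $\Gamma_r=N_r\Z^d$ satisfies $D_v\Gamma_r \subset \Z^d$ when $|v|=r$. Finally, $X$ is a finite disjoint union of closed $\Gamma_r$-invariant sets, each of which is conjugate to $\prod_{|v|=r}X_v$, where $a \in \Gamma_r$ acts on $X_v$ by $\alpha(D_va)$.
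\end{lemma}

\begin{proof}
Take $N_0=1$. For the inductive step, split each $X_v$ with $|v|=r$ according to the coset $a$ and the point of $C_v$ in \eqref{eq:X}. Each piece is invariant under all $b \in 16k\ell_vp_v\Z^d$. It is conjugate to $\prod_\xi X_{v\xi}$, with $b$ acting on $X_{v\xi}$ by $\alpha(S_\xi A_{\ell_v}b)$. So we may take $N_{r+1}=N_r\prod_{|v|=r}16k\ell_vp_v$.
\end{proof}

Theorem \ref{thm:main} follows from the next statement.

\begin{theorem}
Every minimal subset $M \subset X$ is uniquely ergodic, carries a free action, and satisfies $\mc N(M)=\mc K$.
\end{theorem}

\begin{proof}
Freeness follows from Lemma \ref{lem:Xv}(4). By Lemma \ref{lem:Xv}(2), any $x \in M$ agrees with a periodic configuration outside a periodic set of arbitrarily small density. So the frequency of each pattern of $x$ in large cubes converges, uniformly in the position of the cube. Hence the orbit closure $M$ of $x$ is uniquely ergodic.

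By Lemmas \ref{lem:basic} and \ref{lem:Xv}(1), $\mc N(M) \subset \mc K$. Since $\mc N(M)$ is closed and the sets $\mc K_v$ with $|v|=r$ form arbitrarily fine covers of $\mc K$, it remains to show that $\mc N(M)$ meets every $\mc K_v$.

Fix $v$ and let $r=|v|$. Intersecting $M$ with a suitable piece from Lemma \ref{lem:unfold}, we get a nonempty closed $\Gamma_r$-invariant subset $M'$ of $M$. We regard it as a subset of $\prod_{|u|=r}X_u$, and write its points as $x=(x_u)$. By a {\it fiber} we mean a maximal subset of $M'$ on which all coordinates $x_u$ with $u \ne v$ are constant.

\smallskip
{\it The fibers have unbounded cardinality.} Let $p=p_{v'}$ for some $v' \succeq v$, and let $\chi$ be given by Lemma \ref{lem:Xv}(3). Let $b \in \Gamma_r$ be $N_r$ times the standard basis vector which is horizontal for the root above $v$. Then $D_vb=(h,0)$, where the integer $h$ is $N_rB^r$ divided by a power of two. In particular $p \nmid h$.

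Fix $x \in M'$ and a finite set $W \subset \Z^d$. The prime $p$ does not occur at or below any vertex $u \ne v$ of depth $r$. So Lemma \ref{lem:Xv}(2) provides an $N$, not divisible by $p$, such that
\[ |W|\sum_{u \ne v}[\Z^d:D_u\Gamma_r]\,\eta_N(x_u)<1. \]
Hence there is an $a \in \Gamma_r$ such that, for every $u \ne v$, the set $D_ua+W$ contains no $N$-hole of $x_u$. Consider the translates of $x$ by $a+jNb$, for $0 \le j<p$. For $u \ne v$ their $u$-coordinates agree on $W$, because $D_u(Nb) \in N\Z^d$. On their $v$-coordinates $\chi$ takes all $p$ values, because $p \nmid Nh$. Let $W$ increase to $\Z^d$ and pass to a convergent subsequence of these $p$-tuples. Since $\chi$ is continuous, the limit consists of $p$ distinct points in one fiber. There are infinitely many choices of $v'$, so $p$ can be arbitrarily large.

\smallskip
{\it Large fibers give a nonexpansive hyperplane.} We use a relative form of the argument by which Boyle and Lind show that $\mc N$ is nonempty; compare \cite{DMP}. By the pigeonhole principle, for every $R$ some fiber contains distinct points $x,x'$ such that $x_v$ and $x_v'$ agree on the ball of radius $R$ about $0$. Let $g$ be a site of least Euclidean norm at which they differ. Choose $a \in \Gamma_r$ so that $g-D_va$ lies in a fixed finite set of coset representatives for $D_v\Gamma_r$, and translate both points by $a$. Let $R \to \infty$ along a subsequence on which $g-D_va=g_0$ is constant, $g/\|g\|$ converges to a vector $\nu$, and the translated points converge.

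The limits $y,y'$ lie in one fiber. Their $v$-coordinates differ at $g_0$, and agree on the half-space $\{g' : (g'-g_0) \cdot \nu<0\}$. By Lemmas \ref{lem:basic}(4) and \ref{lem:Xv}(1), $\nu^\perp=H_\theta$ for some $\theta \in K_v$. All other coordinates of $y$ and $y'$ are equal. So the distance between their translates by $a \in \Gamma_r$ tends to $0$ as $D_va \cdot \nu \to -\infty$. It follows that $D_v^{-1}H_\theta \in \mc K_v$ is nonexpansive for the action of $\Gamma_r$ on $M'$. By Lemma \ref{lem:basic}, it belongs to $\mc N(M)$.
\end{proof}

\section{Remarks on the examples and further questions}
\label{sec:remarks}

Since $\mc N$ determines the nonexpansive subspaces of every lower dimension, Theorem \ref{thm:main} describes all possibilities for these as well. For instance, suppose that $\mc K$ is a single hyperplane containing no nonzero integer vector. Then every nonzero element of $\Z^d$ acts expansively on $M$, and the action has just one wall.

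The examples keep a trace of their origin as products. By Lemma \ref{lem:unfold}, the ambient system splits after passing to finite index subgroups, and $M$ has finite factors of arbitrarily large size. These factors were also what kept the branches of the forest independent, so a different argument would be needed for the following.

\begin{question}
Can the subshift in Theorem \ref{thm:main} be chosen minimal and topologically mixing?
\end{question}

There are only countably many shifts of finite type, so they cannot realize every closed set. Our local rules are explicit, but we have not made them enforce the hierarchy \eqref{eq:X}. The planar result in \cite{zinoviadis} suggests what one might obtain by doing so.

\begin{question}
For $d \ge 3$, is every nonempty effectively closed set of hyperplanes the nonexpansive set of a $\Z^d$ shift of finite type?
\end{question}

Finally, one may refine $\mc N(X)$ by recording the open half-spaces through the origin on which two distinct points agree. Donoso, Maass and Petite \cite{DMP} proved that for an infinite system these half-spaces have empty intersection. Theorem \ref{thm:main} prescribes only their boundaries.

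\begin{question}
Is every closed family of open half-spaces with empty intersection realized by a subshift? Does minimality impose further restrictions?
\end{question}

\end{document}
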